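\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\wh}{\widehat}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\Av}{Av}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem \ref{thm-main}}
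\newtheorem*{partnertheorem}{Theorem \ref{thm-partners}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cancellation of abelian varieties in derived equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complex abelian varieties $A$ for which $D^b(X\times A)\cong D^b(Y\times A)$ implies $D^b(X)\cong D^b(Y)$, for all smooth projective varieties $X$ and $Y$. They are exactly those with no simple factor of Albert type III or IV. For example, an elliptic curve can be cancelled if and only if it has no complex multiplication. For these $A$, we describe all the equivalences between the two products. We also show that if $A$ is arbitrary and no nonzero abelian variety acts faithfully on $X$, then every Fourier-Mukai partner of $X\times A$ is the product of a partner of $X$ and a partner of $A$.
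\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It is an old problem in algebraic geometry to decide when a common factor can be removed from an isomorphism of products. The same problem arises for derived categories of coherent sheaves. An equivalence $D^b(X)\cong D^b(Y)$ induces an equivalence $D^b(X\times Z)\cong D^b(Y\times Z)$ for every smooth projective variety $Z$, and one needs a converse in order to classify product varieties up to derived equivalence.

Abelian varieties are the source of the difficulty in the projective case. By Fujita's theorem \cite{Fuj}, an isomorphism $X\times Z\cong Y\times Z$ implies $X\cong Y$ unless the Albanese varieties of $X$ and $Z$ have a common isogeny factor. For derived categories there is a further complication: the Fourier-Mukai transform along an abelian factor exchanges translations with line bundles, so an equivalence need not respect either projection. We are led to the following question:
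\begin{itemize}
\item[] For which abelian varieties $A$ does $D^b(X\times A)\cong D^b(Y\times A)$ imply $D^b(X)\cong D^b(Y)$, for all smooth projective varieties $X$ and $Y$?
\end{itemize}
We call such an $A$ \emph{cancellable}. Not every abelian variety is cancellable: Shioda \cite{Shi} found elliptic curves with complex multiplication such that $E'\times E\cong E''\times E$ but $E'\not\cong E''$, and non-isomorphic complex elliptic curves are never derived equivalent. Equivalences between such products have been analysed under strong assumptions on the other factor: by Polishchuk \cite{Pol} and Orlov \cite{Orl} when it is itself an abelian variety, by Zuo \cite{Zuo} when it is a Fano variety, and by Sundelius (see the account in \cite{Zuo}) for autoequivalences of $X\times E$, where $E$ is an elliptic curve and $\Pic^0(X)$ and $\Aut^0(X)$ are trivial. A parallel problem for algebras, with the affine line in place of $A$, is studied in \cite{LWZ}. To our knowledge, no nonzero abelian variety was known to be cancellable.

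Theorem \ref{thm-main} of this article answers the question completely over $\CC$.

\subsection{Main results}

A simple abelian variety is of type I, II, III or IV according as its endomorphism algebra is a totally real field, a totally indefinite quaternion algebra, a totally definite quaternion algebra, or a division algebra whose centre is a CM field. By a simple factor of $A$ we mean a simple factor up to isogeny.

The category $D^b(X\times A)$ has three evident kinds of autoequivalences:
\begin{itemize}
\item the functors $\id\boxtimes\Theta$, where $\Theta$ is an autoequivalence of $D^b(A)$;
\item for each homomorphism $w: A\to\Aut^0(X)\times\Pic^0(X)$, a functor $T_w$ that acts on the fiber $X\times\{a\}$ by the automorphism and line bundle $w(a)$;
\item the analogous functors on $X\times\wh A$, carried over to $X\times A$ by the Fourier-Mukai transform along the second factor.
\end{itemize}
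We call an autoequivalence \emph{elementary} if it lies in the group that these generate (see Section \ref{sec-def-elementary}).

\begin{maintheorem}
Let $A$ be a complex abelian variety.
\begin{itemize}
\item[(A)] Let $X,Y$ be smooth projective varieties. Suppose that no simple factor of $A$ of type III or IV is isogenous to an abelian subvariety of $\Aut^0(X)$. Then every equivalence $\Phi: D^b(X\times A)\to D^b(Y\times A)$ has the form
\[
\Phi\cong(\Psi\boxtimes\id)\circ\Xi,
\]
where $\Psi: D^b(X)\to D^b(Y)$ is an equivalence and $\Xi$ is elementary.
\item[(B)] Suppose $A$ has a simple factor of type III or IV. Then there are smooth projective varieties $X,Y$ of dimension $\dim A+1$ such that $X\times A\cong Y\times A$, but $D^b(X)\not\cong D^b(Y)$.
\end{itemize}
In particular, $A$ is cancellable if and only if all its simple factors are of type I or II.
\end{maintheorem}

The two parts can be read as follows:
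\begin{itemize}
\item Part (A). The hypothesis is empty when $A$ has only factors of types I and II. It is also empty, for every $A$, when $\Aut^0(X)$ contains no nonzero abelian subvariety. The latter holds if $X$ is of general type, if $H^1(\OO_X)=0$, or if the topological Euler characteristic of $X$ is nonzero. No condition is placed on $\Hom(A,\Alb X)$.
\item Part (B). The products are isomorphic, and not merely derived equivalent. For elliptic curves, we conclude that $E$ is cancellable exactly when $\End(E)=\ZZ$.
\end{itemize}

Write $\FM(X)$ for the set of isomorphism classes of smooth projective varieties that are derived equivalent to $X$. In our second result, the product structure on the other side is part of the conclusion.

\begin{partnertheorem}
Let $X$ be a smooth projective variety such that $\Aut^0(X)$ contains no nonzero abelian subvariety, and let $A$ be any abelian variety. Then $(Y,B)\mapsto Y\times B$ is a bijection
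\[
\FM(X)\times\FM(A)\longrightarrow\FM(X\times A).
\]
\end{partnertheorem}

\subsection{Idea of the proofs}

By a theorem of Rouquier \cite{Rou}, the algebraic group $\Aut^0(X)\times\Pic^0(X)$ is a derived invariant. Its largest abelian subvariety $V_X$ carries a skew form, possibly degenerate, and we show that derived equivalences preserve this form. For a product we have an orthogonal decomposition $V_{X\times A}=V_X\times H$, where $H=A\times\wh A$ plays the role of a hyperbolic plane. Averaging over the two factors of $H$ produces an idempotent functor on $D^b(X\times A)$, whose image is $D^b(X)$. The problem thus becomes one of Witt cancellation: we must move an arbitrary isometric copy of $H$ in $V_X\times H$ to the standard one, using only isometries that come from autoequivalences.

The functors $T_w$ and their Fourier-Mukai conjugates act as Eichler transvections. Following the classical arguments of Eichler \cite{Eic} and Bass \cite{Bas}, we use them to reduce to a question on the integral orbits of the isometry group of $H$. In types I and II this group is symplectic, and strong approximation answers the question. In types III and IV it is orthogonal or unitary, and strong approximation fails. We turn this failure into a pair of principal $A$-bundles over a curve.

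\subsection{Isomorphisms vs derived equivalences}

Part (A) has no counterpart for isomorphisms. For \emph{every} nonzero abelian variety $A$, there are non-isomorphic $X,Y$ with $X\times A\cong Y\times A$ (Remark \ref{rem-biregular}). When $A$ has only factors of types I and II, Theorem \ref{thm-main} says that every such pair consists of Fourier-Mukai partners.

\subsection{Relations to other problems}

\subsubsection{Finiteness of Fourier-Mukai partners}
Kawamata \cite{Kaw} conjectured that $\FM(X)$ is always finite. This is true for abelian varieties \cite{Orl}, although it is false in general \cite{Les}. Under the hypothesis of Theorem \ref{thm-partners}, it holds for $X\times A$ if and only if it holds for $X$.

\subsubsection{The Beauville-Bogomolov decomposition}
Huybrechts and Nieper-Wi{\ss}kirchen \cite{HNW} gave evidence that the decomposition of a Ricci-flat manifold is an invariant of its derived category. Theorem \ref{thm-partners} shows that being the product of an abelian variety and a variety with $H^1(\OO)=0$ is a derived invariant property, and that the derived categories of the two factors are then determined separately.

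\subsubsection{Groups of autoequivalences}
Taking $Y=X$ in Theorem \ref{thm-main}(A), we see that under its hypothesis the autoequivalences of $D^b(X\times A)$ are generated by those of $D^b(X)$ and the elementary ones. This applies, for instance, to the product of an arbitrary smooth projective variety with an elliptic curve without complex multiplication.

\subsection{Outline of the paper}

Section \ref{sec-prelim} fixes notation and states the results that we quote. In Section \ref{sec-isometries} we construct the skew form on $V_X$ and prove its invariance. In Section \ref{sec-elementary} we compute the action of the elementary autoequivalences, and give a criterion for an equivalence to be an exterior product. Theorem \ref{thm-main} is proved in Section \ref{sec-main}, and Theorem \ref{thm-partners} in Section \ref{sec-partners}. The two arithmetic lemmas that we need are proved in the appendix.

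\section{Preliminaries}\label{sec-prelim}

All varieties are smooth, connected and projective over $\CC$. Functors between derived categories are $\CC$-linear and exact, and pullbacks, pushforwards and tensor products are derived. We often omit pullbacks along projections from the notation. By Orlov's representability theorem, every equivalence has a Fourier-Mukai kernel. The exterior product of two kernels defines an equivalence $\Psi\boxtimes\Theta$, which takes $E\boxtimes E'$ to $\Psi E\boxtimes\Theta E'$. We refer to \cite[Chapter 5]{Huy} for these facts.

\subsection{Skew forms}

For an abelian variety $B$, we write $\wh B$ for its dual and $\Pc_B$ for the normalised Poincar\'e bundle on $B\times\wh B$. We use $\Pc_B$ to identify $B$ with its double dual. The dual of a homomorphism $u$ is written $\wh u$, and $u:B\to\wh B$ is \emph{symmetric} if $\wh u=u$. Polarisations are symmetric.

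A \emph{skew form} on an abelian variety $V$ is a homomorphism $\psi:V\to\wh V$ with $\wh\psi=-\psi$. For homomorphisms $u:B\to V$ and $u':B'\to V$ we put
\[
\langle u',u\rangle=\wh{u'}\,\psi\, u\in\Hom(B,\wh{B'}).
\]
A homomorphism $F:(V,\psi)\to(V',\psi')$ is \emph{isometric} if $\wh F\psi'F=\psi$.

Throughout, $A$ is a fixed abelian variety, $R=\End(A)$, and $H=A\times\wh A$ carries the skew form $\psi_A(a,\alpha)=(\alpha,-a)$. For homomorphisms $x=(a,\alpha)$ and $x'=(a',\alpha')$ into $H$, we have
\begin{equation}\label{eq-formH}
\langle x',x\rangle=\wh{a'}\alpha-\wh{\alpha'}a.
\end{equation}
Let $U(A)$ be the group of isometric automorphisms of $H$. It contains the maps
\begin{equation}\label{eq-unipotent}
(a,\alpha)\mapsto(a,\alpha+ba),\qquad (a,\alpha)\mapsto(a+b'\alpha,\alpha)
\end{equation}
for all symmetric $b:A\to\wh A$ and $b':\wh A\to A$.

\subsection{Matrix notation and Albert types}\label{sec-albert}

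Write $R_k=R\otimes k$ for a commutative ring $k$. We fix a polarisation of $A$. It identifies $\wh A$ with $A$ up to isogeny, and turns duality into the Rosati involution $*$ of $R_\QQ$. Then $\End(H)\otimes\QQ=M_2(R_\QQ)$, and an endomorphism $g$ of $H$ is isometric if and only if
\begin{equation}\label{eq-Omega}
g^*\Omega g=\Omega,\qquad\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\end{equation}
where $g^*$ is the $*$-transpose. Since the Rosati involution is positive, there is an isomorphism
\begin{equation}\label{eq-albert}
R_\RR\cong\prod_i M_{m_i}(K_i),\qquad K_i\in\{\RR,\HH,\CC\},
\end{equation}
taking $*$ to the conjugate transpose. The simple factors of $A$ of types I and II contribute the terms with $K_i=\RR$, those of type III the terms with $K_i=\HH$, and those of type IV the terms with $K_i=\CC$ \cite[Section 21]{Mum}.

\subsection{The Rouquier isomorphism}

For a variety $X$, put $G_X=\Aut^0(X)\times\Pic^0(X)$. To $g=(\sigma,L)\in G_X$ we attach the autoequivalence $\tau_g=L\otimes\sigma_*(-)$. As $\Aut^0(X)$ acts trivially on $\Pic^0(X)$, we have $\tau_g\tau_{g'}\cong\tau_{gg'}$. The element $g$ is determined by the effect of $\tau_g$ on $\OO_X$ and on skyscraper sheaves.

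\begin{theorem}[{\cite[Th\'eor\`eme 4.18]{Rou}; see also \cite[Section 3]{PS}}]\label{thm-rouquier}
An equivalence $\Phi:D^b(X)\to D^b(Y)$ induces an isomorphism of algebraic groups $\Phi_*:G_X\to G_Y$ such that $\Phi\tau_g\Phi^{-1}\cong\tau_{\Phi_*g}$ for all $g\in G_X$.
\end{theorem}

For an abelian variety we have $G_A=A\times\wh A$, and there is a converse.

\begin{theorem}[{\cite{Pol}, \cite[Section 4]{Orl}}]\label{thm-orlov}
Let $A,B$ be abelian varieties. Every isometric isomorphism $A\times\wh A\to B\times\wh B$ equals $\Theta_*$ for some equivalence $\Theta:D^b(A)\to D^b(B)$.
\end{theorem}

We will use the next lemma twice.

\begin{lemma}\label{lem-linebundle}
Let $\Theta$ be an autoequivalence of $D^b(X\times B)$ such that $\Theta(E\boxtimes\OO_b)\cong E\boxtimes\OO_b$ for all $E\in D^b(X)$ and all closed points $b\in B$. Then $\Theta\cong N\otimes(-)$ for a unique $N\in\Pic(B)$.
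\end{lemma}

\begin{proof}
The functor $\Theta$ fixes every skyscraper sheaf, so it is the tensor product with a line bundle \cite[Corollary 5.23]{Huy}. Taking $E=\OO_X$ shows that this line bundle is trivial on every $X\times\{b\}$. Hence it is the pullback of a unique line bundle on $B$.
\end{proof}

\subsection{Three results from algebra}

\begin{lemma}[{\cite[Lemma 6.4]{Bas}}]\label{lem-bass}
Let $\Lambda$ be a finite ring or a finite-dimensional algebra over a field. If $a\in\Lambda$ and $I$ is a left ideal with $\Lambda a+I=\Lambda$, then $a+I$ contains a unit.
\end{lemma}

A hermitian form over a ring with involution $\dagger$ is \emph{even} if it can be written as $\beta(y,y')+\beta(y',y)^\dagger$ with $\beta$ sesquilinear. The following is First's version of Witt's extension theorem, in the case of the maximal form parameter.

\begin{theorem}[\cite{Fir}]\label{thm-witt}
Let $\Lambda$ be a semiperfect ring with involution, for instance a finite algebra over $\QQ$ or $\ZZ_p$. Let $P$ be a finitely generated projective $\Lambda$-module with a unimodular even hermitian form. Then every isometry between two direct summands of the module $P$ extends to an isometry of $P$.
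\end{theorem}

Here the restriction of the form to the summands may be degenerate. Lastly, let $\Af$ be the ring of finite adeles of $\QQ$.

\begin{theorem}[Strong approximation]\label{thm-sa}
Let $\bS$ be a connected linear algebraic group over $\QQ$. Suppose that its quotient by the unipotent radical is semisimple and simply connected, and has no compact simple factor over $\RR$. Then $\bS(\QQ)$ is dense in $\bS(\Af)$.
\end{theorem}

For semisimple groups this is \cite[Theorem 7.12]{PR}. The general case follows, because $\bS$ is the product, as a variety, of a Levi subgroup and an affine space.

\section{Derived equivalences as isometries}\label{sec-isometries}

In this section, we extend to all varieties the fact, proved in \cite{Orl} for abelian varieties, that $\Phi_*$ is an isometry. As in \cite{Pol}, the form arises as a commutator with values in line bundles.

Abelian subvarieties of a connected algebraic group are central, so there is a largest one. Let $\Ab(X)$ be the largest abelian subvariety of $\Aut^0(X)$. Then
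\[
V_X=\Ab(X)\times\Pic^0(X)
\]
is the largest abelian subvariety of $G_X$. Hence every $\Phi_*$ restricts to an isomorphism $V_X\to V_Y$, which we again denote by $\Phi_*$.

Fix a point $x_0\in X$. Pulling back along the orbit map $t\mapsto t\cdot x_0$ gives a homomorphism
\[
\nu:\Pic^0(X)\to\wh{\Ab(X)}.
\]
Its dual $\wh\nu:\Ab(X)\to\Alb(X)$ describes the action of $\Ab(X)$ on $\Alb(X)$ by translations, and does not depend on $x_0$. Define homomorphisms $V_X\to\wh{V_X}$ by
\begin{equation}\label{eq-psi}
\beta_X(t,L)=(\nu L,0),\qquad\psi_X=\beta_X-\wh{\beta_X}:(t,L)\mapsto(\nu L,-\wh\nu t).
\end{equation}
Then $\psi_X$ is a skew form. For $X=A$ it is the form $\psi_A$ on $H$. By the K\"unneth formula for $H^0$ of the tangent bundle and for $H^1(\OO)$, we have $G_{X\times A}=G_X\times H$. Therefore
\[
V_{X\times A}=V_X\times H,\qquad\psi_{X\times A}=\psi_X\times\psi_A.
\]

Let $\Lc$ be the Poincar\'e bundle on $X\times\Pic^0(X)$ that is trivial along $\{x_0\}\times\Pic^0(X)$. Given an abelian variety $B$ and a homomorphism $u=(\sigma,\lambda):B\to V_X$, let $\tilde\sigma$ be the automorphism $(x,b)\mapsto(\sigma(b)x,b)$ of $X\times B$, and put $\Lc_\lambda=(\id\times\lambda)^*\Lc$. We define an autoequivalence of $D^b(X\times B)$ by
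\[
T_u=\Lc_\lambda\otimes\tilde\sigma_*(-).
\]
It commutes with tensoring by line bundles from $B$, and it satisfies
\begin{equation}\label{eq-fibers}
T_u(E\boxtimes\OO_b)\cong\tau_{u(b)}E\boxtimes\OO_b.
\end{equation}

\begin{lemma}\label{lem-cocycle}
For homomorphisms $u=(\sigma,\lambda)$ and $u'=(\sigma',\lambda')$ from $B$ to $V_X$, we have $T_uT_{u'}\cong c_X(u,u')\otimes T_{u+u'}$, where
\[
c_X(u,u')=(\sigma,\nu\lambda')^*\Pc_{\Ab(X)}^{-1}=(u,\beta_Xu')^*\Pc_{V_X}^{-1}\in\Pic(B).
\]
\end{lemma}

\begin{proof}
We have $T_uT_{u'}\cong\Lc_\lambda\otimes\tilde\sigma_*\Lc_{\lambda'}\otimes\tilde\sigma_*\tilde\sigma'_*(-)$. The line bundles $\Lc_\lambda\otimes\tilde\sigma_*\Lc_{\lambda'}$ and $\Lc_{\lambda+\lambda'}$ agree on every $X\times\{b\}$. So they differ by a line bundle from $B$, which can be read off along $\{x_0\}\times B$. It is the pullback of $\Lc$ under $b\mapsto(\sigma(-b)x_0,\lambda'(b))$. By the seesaw principle, the pullback of $\Lc$ under $(t,L)\mapsto(t\cdot x_0,L)$ is $(\id\times\nu)^*\Pc_{\Ab(X)}$. This gives the stated formula.
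\end{proof}

\begin{lemma}\label{lem-conjugate}
Let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence, and write $\Phi_B=\Phi\boxtimes\id_{D^b(B)}$. There is a line bundle $N$ on $V_X$ such that, for all homomorphisms $u,u':B\to V_X$,
\begin{gather}
\Phi_BT_u\Phi_B^{-1}\cong u^*N\otimes T_{\Phi_*u},\label{eq-conjugate}\\
c_X(u,u')\otimes(u+u')^*N\cong c_Y(\Phi_*u,\Phi_*u')\otimes u^*N\otimes u'^*N.\label{eq-coboundary}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq-fibers} and Theorem \ref{thm-rouquier}, the autoequivalence $T_{\Phi_*u}^{-1}\Phi_BT_u\Phi_B^{-1}$ fixes every $E\boxtimes\OO_b$. By Lemma \ref{lem-linebundle}, it is the tensor product with some $N_u\in\Pic(B)$. For a homomorphism $h:B'\to B$, base change shows that $(\id\times h)^*$ intertwines $\Phi_B$ with $\Phi_{B'}$, and $T_u$ with $T_{uh}$, and likewise on $Y$. Evaluating on the structure sheaf gives $N_{uh}\cong h^*N_u$. Thus \eqref{eq-conjugate} holds with $N=N_{\id}$. Conjugating the isomorphism in Lemma \ref{lem-cocycle} by $\Phi_B$ now gives \eqref{eq-coboundary}.
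\end{proof}

\begin{proposition}\label{prop-isometry}
For every equivalence $\Phi:D^b(X)\to D^b(Y)$, the isomorphism $\Phi_*:V_X\to V_Y$ is isometric.
\end{proposition}

\begin{proof}
Write $F=\Phi_*$. The terms of \eqref{eq-coboundary} that involve $N$ are symmetric in $u$ and $u'$, so
\[
c_X(u,u')^{-1}\otimes c_X(u',u)\cong c_Y(Fu,Fu')^{-1}\otimes c_Y(Fu',Fu).
\]
Take $u,u'$ to be the two projections of $V_X\times V_X$. The left-hand side becomes $(\id\times\psi_X)^*\Pc_{V_X}$, and the right-hand side becomes
\[
(F\times\psi_YF)^*\Pc_{V_Y}\cong(\id\times\wh F\psi_YF)^*\Pc_{V_X}.
\]
The universal property of the Poincar\'e bundle gives $\psi_X=\wh F\psi_YF$.
\end{proof}

\section{Elementary autoequivalences}\label{sec-elementary}

\subsection{Definition and action on $V_X\times H$}\label{sec-def-elementary}

Let $\mathcal F:D^b(\wh A)\to D^b(A)$ be the Fourier-Mukai transform with kernel $\Pc_A$. For a homomorphism $w':\wh A\to V_X$, put
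\[
T'_{w'}=(\id\boxtimes\mathcal F)\circ T_{w'}\circ(\id\boxtimes\mathcal F)^{-1}.
\]
An autoequivalence of $D^b(X\times A)$ is \emph{elementary} if it belongs to the group generated by the functors $\id\boxtimes\Theta$, $T_w$ and $T'_{w'}$. Here $\Theta$ runs over the autoequivalences of $D^b(A)$, while $w\in\Hom(A,V_X)$ and $w'\in\Hom(\wh A,V_X)$. An automorphism of $V_X\times H$ is called elementary if it equals $\Xi_*$ for an elementary $\Xi$.

\begin{lemma}\label{lem-transvections}
The following automorphisms of $V_X\times A\times\wh A$ are elementary:
\begin{itemize}
\item[(i)] $\id\times g$, for any $g\in U(A)$;
\item[(ii)] for any $w:A\to V_X$, a map
\[
(v,a,\alpha)\mapsto(v+wa,\ a,\ \alpha-\wh w\psi_Xv+ma),
\]
where $m:A\to\wh A$ is a homomorphism depending on $w$;
\item[(iii)] for any $w:\wh A\to V_X$, a map
\[
(v,a,\alpha)\mapsto(v+w\alpha,\ a+\wh w\psi_Xv+m\alpha,\ \alpha),
\]
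where $m:\wh A\to A$ is a homomorphism depending on $w$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from Theorem \ref{thm-orlov}.

For (ii), the functor $\tau_{(v,a,\alpha)}$ takes $E\boxtimes\OO_b$ to $\tau_vE\boxtimes\OO_{b+a}$. By \eqref{eq-fibers}, its conjugate by $T_w$ takes $E\boxtimes\OO_b$ to $\tau_{v+wa}E\boxtimes\OO_{b+a}$. Also, $T_w$ commutes with $\tau_{(0,0,\alpha)}$. Hence
\[
(T_w)_*(v,a,\alpha)=(v+wa,\ a,\ \alpha+\ell v+ma)
\]
for some homomorphisms $\ell$ and $m$. The inclusions of $A$ and $V_X$ are orthogonal. By Proposition \ref{prop-isometry}, so are their images $(w,1,m)$ and $(1,0,\ell)$. By \eqref{eq-formH}, this says that $\wh w\psi_X+\ell=0$.

For (iii), the map $\mathcal F_*$ interchanges the factors $A$ and $\wh A$, up to signs \cite[(3.1)]{Muk}. So by the case just treated, for a suitable choice of sign the functor $T'_{\pm w}$ acts as $(v,a,\alpha)\mapsto(v+w\alpha,a+\ell v+m\alpha,\alpha)$ for some $\ell,m$. The orthogonality of $(w,m,1)$ and $(1,\ell,0)$ gives $\wh w\psi_X-\ell=0$.
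\end{proof}

\subsection{Recovering $D^b(X)$ by averaging}

For a variety $Z$, a homomorphism $u:B\to V_Z$ and a line bundle $M$ on $B$, define an endofunctor of $D^b(Z)$ by
\[
\Av_{u,M}(E)=\mathrm{pr}_{Z*}\,T_u(E\boxtimes M).
\]
If $\Phi$ is an equivalence with source $D^b(Z)$, then \eqref{eq-conjugate} gives
\begin{equation}\label{eq-average}
\Phi\circ\Av_{u,\OO_B}\cong\Av_{\Phi_*u,\,u^*N}\circ\,\Phi.
\end{equation}

\begin{proposition}\label{prop-product}
Let $\Phi:D^b(X\times A)\to D^b(Y\times A)$ be an equivalence such that $\Phi_*(0,h)=(0,h)$ for all $h\in H$. Then $\Phi\cong\Psi\boxtimes\Theta$ for an equivalence $\Psi:D^b(X)\to D^b(Y)$ and an autoequivalence $\Theta$ of $D^b(A)$.
\end{proposition}

\begin{proof}
We take base points on the two products that lie over $0\in A$. On either product, let $u$ and $u'$ be the inclusions of $A$ and $\wh A$ into the corresponding $V$. By assumption, $\Phi_*u=u$ and $\Phi_*u'=u'$. The line bundle $c$ of Lemma \ref{lem-cocycle} is trivial if both its arguments factor through $u$, and also if both factor through $u'$. Hence \eqref{eq-coboundary} shows that $M=u^*N$ satisfies $\mu^*M\cong M\boxtimes M$, where $\mu$ is the addition map. The same holds for $M'=u'^*N$. That is,
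\[
M\in\Pic^0(A),\qquad M'\in\Pic^0(\wh A).
\]

We compute the two averages on $Y\times A$. Let $q:Y\times A\to Y$ be the projection. From $\mu^*M\cong M\boxtimes M$, the projection formula and base change, we get
\[
\Av_{u,M}(E)=(\id\times\mu)_*(E\boxtimes M)\cong M\otimes q^*q_*(E\otimes M^{-1}).
\]
Next, $\mathcal F(M')\cong\OO_{a_0}[-n]$ for some point $a_0\in A$, where $n=\dim A$ \cite{Muk}. If $j$ is the inclusion of $Y\times\{a_0\}$, then
\[
\Av_{u',M'}(E)\cong E\otimes\mathcal F(M')\cong j_*j^*E[-n].
\]
Writing $q_M=q_*(-\otimes M^{-1})$, we obtain $\Av_{u',M'}\Av_{u,M}\cong j_*q_M[-n]$. The same computation on $X\times A$, with trivial line bundles, gives $i_*p_*[-n]$, where $i$ is the inclusion of $X\times\{0\}$ and $p$ is the projection to $X$. By \eqref{eq-average},
\begin{equation}\label{eq-idempotent}
\Phi\circ i_*p_*\cong j_*q_M\circ\Phi.
\end{equation}

Now set $\Psi=q_M\Phi i_*$ and $\Psi'=p_*\Phi^{-1}j_*$. Since $p_*i_*\cong\id$ and $q_Mj_*\cong\id$, the isomorphism \eqref{eq-idempotent} yields
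\begin{align*}
\Psi'\Psi&=p_*(\Phi^{-1}j_*q_M\Phi)i_*\cong p_*i_*p_*i_*\cong\id,\\
\Psi\Psi'&=q_M(\Phi i_*p_*\Phi^{-1})j_*\cong q_Mj_*q_Mj_*\cong\id.
\end{align*}
So $\Psi$ is an equivalence. Moreover, $\Phi i_*\cong\Phi i_*p_*i_*\cong j_*\Psi$. As $\Phi$ commutes with the translations $t_a$ of $A$, it follows that $\Phi(E\boxtimes\OO_a)\cong\Psi E\boxtimes\OO_{a+a_0}$ for all $E$ and $a$. Applying Lemma \ref{lem-linebundle} to $(\Psi\boxtimes t_{a_0*})^{-1}\circ\Phi$ finishes the proof.
\end{proof}

\section{Equivalences of products vs equivalences of factors}\label{sec-main}

We now come to the main theorem.

\begin{theorem}[Cancellation]\label{thm-main}
Let $A$ be a complex abelian variety.
\begin{itemize}
\item[(A)] Let $X,Y$ be smooth projective varieties. Suppose that no simple factor of $A$ of type III or IV is isogenous to an abelian subvariety of $\Aut^0(X)$. Then every equivalence $\Phi: D^b(X\times A)\to D^b(Y\times A)$ has the form
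\[
\Phi\cong(\Psi\boxtimes\id)\circ\Xi,
\]
where $\Psi: D^b(X)\to D^b(Y)$ is an equivalence and $\Xi$ is elementary.
\item[(B)] Suppose $A$ has a simple factor of type III or IV. Then there are smooth projective varieties $X,Y$ of dimension $\dim A+1$ such that $X\times A\cong Y\times A$, but $D^b(X)\not\cong D^b(Y)$.
\end{itemize}
In particular, $A$ is cancellable if and only if all its simple factors are of type I or II.
\end{theorem}

\subsection{Proof of Theorem \ref{thm-main}(A)}

The main point is the following transitivity statement.

\begin{proposition}\label{prop-transitive}
Let $X$ and $A$ be as in Theorem \ref{thm-main}(A), and let $\kappa:H\to V_X\times H$ be an isometric homomorphism. Then there is an elementary autoequivalence $\Xi$ such that $\Xi_*\kappa(h)=(0,h)$ for all $h\in H$.
\end{proposition}

\begin{proof}
We repeatedly replace $\kappa$ by its composition with an elementary automorphism, without changing the notation. Let $e$ and $f$ be the restrictions of $\kappa$ to $A$ and $\wh A$, and write
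\[
e=(v,a,\alpha),\qquad v:A\to V_X,\quad a\in R,\quad\alpha:A\to\wh A.
\]
At every stage $\kappa$ is isometric, so
\begin{equation}\label{eq-hyperbolic}
\langle e,e\rangle=0,\qquad\langle f,f\rangle=0,\qquad\langle e,f\rangle=1_{\wh A},\qquad\langle f,e\rangle=-1_A.
\end{equation}
Consider the left ideals of $R$
\[
I=\Hom(\wh A,A)\,\alpha,\qquad I'=\{\wh w\psi_Xv: w\in\Hom(\wh A,V_X)\}.
\]
Expanding the last equation in \eqref{eq-hyperbolic}, we see that at every stage
\begin{equation}\label{eq-unimodular}
Ra+I+I'=R.
\end{equation}
The maps in Lemma \ref{lem-transvections}(iii) leave $\alpha$ unchanged. Modulo $I$, they add to $a$ any prescribed element of $I'$.

\smallskip
\emph{Step 1: we may assume that $(a,\alpha):A\to H$ has finite kernel.} By \eqref{eq-unimodular} and Lemma \ref{lem-bass}, the set $a+I_\QQ+I'_\QQ$ contains a unit of $R_\QQ$. Being a unit is the non-vanishing of a polynomial, and a lattice is Zariski dense in its rational span. Hence $a+r+r'$ is an isogeny for some $r\in I$ and $r'\in I'$. After we add $r'$ to $a$ modulo $I$, the set $a+I$ contains an isogeny. This isogeny factors through $(a,\alpha)$.

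\smallskip
\emph{Step 2: we may assume that $\alpha$ is an isogeny.} By \eqref{eq-unipotent} and Lemma \ref{lem-transvections}(i), it suffices to find a symmetric $b$ such that $\alpha+ba$ is an isogeny. The symmetric homomorphisms form a lattice in the self-adjoint part of $R_\RR$. By Zariski density again, we may therefore work in a single factor $M_m(K)$ of \eqref{eq-albert}. There the matrices $a$ and $\alpha$ have no common nonzero kernel vector, by Step 1.

Choose a self-adjoint $b$ for which $\alpha_b=\alpha+ba$ has maximal rank, and suppose $\alpha_bz=0$ with $z\ne0$. Then $az\neq0$. A real vector space is not a union of two proper subspaces, so there is a $y\in K^m$ outside the image of $\alpha_b$ with $y^*az\neq0$. The kernel of $\alpha_b+yy^*a$ is then $\ker\alpha_b\cap\ker(y^*a)$, which is strictly smaller than $\ker\alpha_b$. This contradicts the choice of $b$. Hence $\alpha_b$ is invertible.

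\smallskip
\emph{Step 3: we may assume that $(a,\alpha)$ has a left inverse $H\to A$.} Let $\ell$ be the degree of $\alpha$, so that $\ell R\subseteq I$. By \eqref{eq-unimodular} and Lemma \ref{lem-bass} for the finite ring $R/\ell R$, there are $r\in I$ and $r'\in I'$ such that $a+r+r'$ is a unit modulo $\ell$. After we add $r'$ to $a$ modulo $I$, we have $Ra+I=R$, as required.

\smallskip
\emph{Step 4: we may assume that $a=1$.} Put $x=(a,\alpha)$ and $v=(\sigma,\lambda)$, where $\sigma:A\to\Ab(X)$. From $\langle e,e\rangle=0$ and \eqref{eq-psi}, we get
\[
\langle x,x\rangle=-\wh v\psi_Xv=\wh\lambda\,\wh\nu\,\sigma-\wh\sigma\,\nu\lambda.
\]
Each term on the right factors through $\sigma(A)$ or its dual. By hypothesis, $\sigma(A)$ has no simple factor of type III or IV. So $\langle x,x\rangle$ vanishes on all simple abelian subvarieties of $A$ of these types. By Lemma \ref{lem-orbit} in the appendix, some $g\in U(A)$ takes $x$ to a homomorphism whose first component is $1$.

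\smallskip
\emph{Step 5: conclusion.} Lemma \ref{lem-transvections}(ii) with $w=-v$ brings $e$ to the form $(0,1,\alpha)$. Now $\langle e,e\rangle=0$ says that $\alpha$ is symmetric, so \eqref{eq-unipotent} brings $e$ to $(0,1,0)$. The equation $\langle e,f\rangle=1$ then forces $f=(v',a',1)$. Lemma \ref{lem-transvections}(iii) with $w=-v'$ fixes $e$ and brings $f$ to the form $(0,a'',1)$. Here $a''$ is symmetric, since $\langle f,f\rangle=0$. The second map in \eqref{eq-unipotent}, with $b'=-a''$, fixes $e$ and brings $f$ to $(0,0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(A)]
By Proposition \ref{prop-isometry}, the homomorphism $\kappa:h\mapsto\Phi_*^{-1}(0,h)$ is isometric. Let $\Xi$ be given by Proposition \ref{prop-transitive}. Then $\Phi\circ\Xi^{-1}$ satisfies the hypothesis of Proposition \ref{prop-product}. Hence
\[
\Phi\cong(\Psi\boxtimes\id)\circ(\id\boxtimes\Theta)\circ\Xi,
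\]
and $(\id\boxtimes\Theta)\circ\Xi$ is elementary.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}(B)}

We use a classical device for producing failures of cancellation: two principal bundles, each induced from the other, become isomorphic after multiplication by the structure group. The work lies in distinguishing their derived categories.

Let $A\neq0$. Choose a curve $C$ of genus greater than $\dim A$ whose Jacobian $J=\Pic^0(C)$ has $\End(J)=\ZZ$. Such curves exist in every genus at least two (see e.g.\ \cite{Zar}). As $J$ is simple, there is no nonzero homomorphism between $J$ and $H$ in either direction.

Put $\Gamma=H_1(\wh A,\ZZ)\subset\Lie\wh A$. Fix a prime $p$ and a homomorphism $\iota:\Gamma\to J[p]$ with kernel $p\Gamma$. For $d\in\End(\wh A)$, define
\[
P_d=(J\times\Lie\wh A)\big/\{(\iota(d\gamma),\gamma):\gamma\in\Gamma\}.
\]
This complex torus is isogenous to $J\times\wh A$, so it is an abelian variety. It sits in an exact sequence $0\to J\to P_d\to\wh A\to0$, whose dual we write as
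\[
0\to A\to B_d\to\Alb(C)\to0.
\]
Embed $C$ in $\Alb(C)$, and let $X_d\subset B_d$ be its preimage. Then $X_d\to C$ is a principal $A$-bundle, and $X_d$ is a smooth projective variety of dimension $\dim A+1$.

\begin{lemma}\label{lem-Xd}
We have $\Aut^0(X_d)=A$ and $\Pic^0(X_d)=P_d$. The skew form on $V_{X_d}=A\times P_d$ is the pullback of $\psi_A$ under the projection $A\times P_d\to H$.
\end{lemma}

\begin{proof}
The curve $C$ has no nonzero vector fields, so every vector field on $X_d$ is vertical. The vertical tangent bundle is $\Lie A\otimes\OO$, and $A$ acts faithfully. Hence $\Aut^0(X_d)=A$.

The extension $B_d$ splits as an extension of real tori. So the inclusion $X_d\subset B_d$ is diffeomorphic to $A\times C\subset A\times\Alb(C)$, and it induces an isomorphism on $H_1(-,\ZZ)$. Therefore $\Alb(X_d)=B_d$ and $\Pic^0(X_d)=P_d$. The map $\wh\nu$ is the inclusion $A\to B_d$, so $\nu$ is the projection $P_d\to\wh A$. The last assertion now follows from \eqref{eq-psi}.
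\end{proof}

\begin{lemma}\label{lem-stable}
If $d$ is a unit modulo $p$, then $X_d\times A\cong X_1\times A$.
\end{lemma}

\begin{proof}
Choose $d'$ with $dd'\equiv1$ modulo $p$. The automorphism
\[
h=\begin{pmatrix}1&d\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}\begin{pmatrix}1&d'\\0&1\end{pmatrix}=\begin{pmatrix}d&dd'-1\\1&d'\end{pmatrix}
\]
of $\wh A\times\wh A$ has first row congruent to $(d,0)$ modulo $p$. Hence $\id_J\times\Lie(h)$ descends to an isomorphism $P_d\times\wh A\to P_1\times\wh A$ that is the identity on $J$. Its dual is an isomorphism $B_1\times A\to B_d\times A$ over $\Alb(C)$. We restrict it to the preimages of $C$.
\end{proof}

\begin{lemma}\label{lem-congruence}
If $D^b(X_d)\cong D^b(X_1)$, then there is a $g\in U(A)$ whose lower right entry $\delta\in\End(\wh A)$ is congruent to $\pm d$ modulo $p$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop-isometry}, there is an isometric isomorphism $F:V_{X_d}\to V_{X_1}$. By Lemma \ref{lem-Xd},
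\[
V_{X_d}=(J\times\Lie H)\big/\{(\iota(d\gamma_2),\gamma):\gamma=(\gamma_1,\gamma_2)\in H_1(A,\ZZ)\oplus\Gamma\}.
\]
The decomposition $\Lie J\oplus\Lie H$ of its Lie algebra comes from an isogeny with $J\times H$. There are no nonzero homomorphisms between $J$ and $H$, so $F$ respects this decomposition. It acts on $J$ by $\pm1$, and it induces an automorphism $g$ of the quotient $H$. As both skew forms are pulled back from $H$, we have $g\in U(A)$.

For $\gamma_2\in\Gamma$, the image $(\pm\iota(d\gamma_2),g(0,\gamma_2))$ of $(\iota(d\gamma_2),(0,\gamma_2))$ must be zero in $V_{X_1}$. This means that $\pm\iota(d\gamma_2)=\iota(\delta\gamma_2)$. Thus $\delta\mp d$ maps $\Gamma$ into $p\Gamma$, and so it is divisible by $p$ in $\End(\wh A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(B)]
By Lemma \ref{lem-spinor} in the appendix, we can choose $p$ and a unit $d$ modulo $p$ for which the conclusion of Lemma \ref{lem-congruence} fails. Then $D^b(X_d)\not\cong D^b(X_1)$, whereas $X_d\times A\cong X_1\times A$ by Lemma \ref{lem-stable}.
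\end{proof}

\begin{remark}\label{rem-biregular}
Let $A$ be any abelian variety of dimension $n>0$, and take $d=2$ and $p>2^{2n}$. An isomorphism $X_2\cong X_1$ would give $P_2\cong P_1$. As in the proof of Lemma \ref{lem-congruence}, it would then give an automorphism $\delta\equiv\pm2$ of $\wh A$. Taking determinants on $\Gamma$, we would get $1\equiv2^{2n}$ modulo $p$, which is false. So $X_2\not\cong X_1$, although $X_2\times A\cong X_1\times A$.
\end{remark}

\section{Fourier-Mukai partners of products}\label{sec-partners}

By the Nishi-Matsumura theorem (\cite{Mat}; see also \cite[Section 2]{PS}), the kernel of the natural homomorphism $\Aut^0(X)\to\Alb(X)$ is affine. Hence $\wh\nu:\Ab(X)\to\Alb(X)$ has finite kernel. In particular, $\Ab(X)=0$ if and only if $\psi_X=0$, and this condition is a derived invariant by Proposition \ref{prop-isometry}. If $\Ab(X)\neq0$, then $X$ has a nonzero Albanese variety, infinitely many automorphisms and a nowhere vanishing vector field. This accounts for the examples listed in the introduction.

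\begin{theorem}\label{thm-partners}
Let $X$ be a smooth projective variety such that $\Aut^0(X)$ contains no nonzero abelian subvariety, and let $A$ be any abelian variety. Then $(Y,B)\mapsto Y\times B$ is a bijection
\[
\FM(X)\times\FM(A)\longrightarrow\FM(X\times A).
\]
\end{theorem}

\begin{proof}
Let $Z\in\FM(X\times A)$, and put $B=\Ab(Z)$. By Proposition \ref{prop-isometry}, $V_Z$ is isometric to $\Pic^0(X)\times H$ with the form $0\times\psi_A$. Hence $\ker\psi_Z$ is connected, it is a direct factor of $V_Z$, and the quotient by it is isometric to $H$.

On the other hand, $\ker\psi_Z=\ker\wh\nu\times\ker\nu$ by \eqref{eq-psi}. Since $\ker\wh\nu$ is finite, it must be trivial, and $\nu:\Pic^0(Z)\to\wh B$ is surjective. A retraction of $V_Z$ onto $\ker\psi_Z$ restricts to a retraction of $\Pic^0(Z)$ onto $\ker\nu$. So $\nu$ has a section, and dually $\wh\nu:B\to\Alb(Z)$ has a retraction. Composing the latter with the Albanese map, we obtain a morphism $h:Z\to B$ such that
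\[
h(b\cdot z)=b+h(z)\qquad\text{for all }b\in B,\ z\in Z.
\]
Let $Y=h^{-1}(0)$. The action map $Y\times B\to Z$ is then an isomorphism. In particular, $Y$ is smooth and connected.

The quotient $V_Z/\ker\psi_Z$ is $B\times\wh B$ with the form $\psi_B$. So $D^b(B)\cong D^b(A)$ by Theorem \ref{thm-orlov}. It follows that $D^b(X\times A)\cong D^b(Y\times A)$, and Theorem \ref{thm-main}(A) gives $Y\in\FM(X)$. This proves surjectivity.

Taking $X$ to be a point, we recover the fact that every member of $\FM(A)$ is an abelian variety \cite{HNW}. For injectivity, let $Y\in\FM(X)$ and $B\in\FM(A)$. Then $\Ab(Y)=0$. So $Z=Y\times B$ determines both $B=\Ab(Z)$ and $Y=Z/\Ab(Z)$.
\end{proof}

\appendix

\section{Arithmetic of the group $U(A)$}

This appendix contains the two lemmas quoted in Section \ref{sec-main}. They depend only on Section \ref{sec-prelim}.

Let $\Lambda=\End(H)$, with the involution $g^\dagger=\psi_A^{-1}\wh g\,\psi_A$. For a commutative ring $k$, put $\Lambda_k=\Lambda\otimes k$ and
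\[
\bU(k)=\{g\in\Lambda_k: g^\dagger g=gg^\dagger=1\}.
\]
Then $\bU(\ZZ)=U(A)$. Over $\QQ$, the group $\bU$ is the linear algebraic group defined by \eqref{eq-Omega}.

\begin{lemma}\label{lem-orbit}
Let $x=(a,\alpha):A\to H$ be a homomorphism with a left inverse. Suppose that $\langle x,x\rangle:A\to\wh A$ vanishes on every simple abelian subvariety of type III or IV. Then $x$ lies in the $U(A)$-orbit of $x_0=(1,\wh a\alpha)$.
\end{lemma}

\begin{proof}
By \eqref{eq-formH}, we have $\langle x_0,x_0\rangle=\wh a\alpha-\wh\alpha a=\langle x,x\rangle$. We proceed in three steps.

(i) \emph{For $k=\QQ$ and for $k=\ZZ_p$, there is a $g_k\in\bU(k)$ with $g_kx_0=x$.} Let $\varepsilon\in\Lambda$ be the projector onto $A$ along $\wh A$. Then $\varepsilon^\dagger=1-\varepsilon$. The hermitian form $(r,r')\mapsto r^\dagger r'$ on the right $\Lambda_k$-module $\Lambda_k$ is unimodular. It is also even, since it is the hermitian form attached to $\beta(r,r')=r^\dagger\varepsilon r'$.

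Regard $x$ and $x_0$ as elements of $\Lambda\varepsilon$, by composing them with the projection $H\to A$. Then $x^\dagger x=x_0^\dagger x_0$, and there are $y,y_0\in\Lambda$ with $yx=y_0x_0=\varepsilon$. The right ideals $x_0\Lambda_k$ and $x\Lambda_k$ are generated by the idempotents $x_0y_0$ and $xy$, so they are direct summands. The map $x_0r\mapsto xr$ is well defined, being left multiplication by $xy_0$, and it is an isometry between them. By Theorem \ref{thm-witt}, it extends to an isometry of $\Lambda_k$. This isometry is left multiplication by the required $g_k$.

(ii) \emph{The stabiliser $\bS\subset\bU_\QQ$ of $x_0$ satisfies the hypotheses of Theorem \ref{thm-sa}.} These hypotheses can be checked over $\RR$. By \eqref{eq-Omega} and \eqref{eq-albert}, $\bU_\RR$ is the product of the isometry groups of the spaces $K_i^{2m_i}$, with the skew-hermitian forms $(z,z')\mapsto z^*\Omega z'$. The image of $x_0$ in $K_i^{2m_i}$ is a subspace $W_i$ of dimension $m_i$, and $\bS_\RR$ is the product of the pointwise stabilisers of the $W_i$.
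\begin{itemize}
\item If $K_i=\HH$ or $\CC$, then $W_i$ is totally isotropic, by the hypothesis on $\langle x,x\rangle$. In a hyperbolic basis that begins with a basis of $W_i$, the pointwise stabiliser is the group of matrices $\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$ with $c=c^*$. This is a vector group.
\item If $K_i=\RR$, then the form is symplectic. Write $W_i=W'\oplus W''$, where $W'=W_i\cap W_i^\perp$ and $W''$ is nondegenerate. The pointwise stabiliser of $W_i$ is the pointwise stabiliser of the isotropic subspace $W'$ in $\mathrm{Sp}(W''^\perp)$. This is an extension of $\mathrm{Sp}(W_i^\perp/W')$ by a connected unipotent group.
\end{itemize}
Hence $\bS$ is connected, and over $\RR$ its reductive quotient is a (possibly empty) product of split symplectic groups.

(iii) The element $(g_\QQ^{-1}g_{\ZZ_p})_p$ lies in $\bS(\Af)$, and $\bS(\Af)\cap\prod_p\bU(\ZZ_p)$ is an open subgroup of $\bS(\Af)$. By Theorem \ref{thm-sa}, there is an $s\in\bS(\QQ)$ such that $s^{-1}g_\QQ^{-1}g_{\ZZ_p}\in\bU(\ZZ_p)$ for all $p$. Then $g=g_\QQ s$ lies in $\bU(\QQ)$ and in every $\bU(\ZZ_p)$. So $g\in U(A)$, and $gx_0=x$.
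\end{proof}

\begin{lemma}\label{lem-spinor}
Suppose $A$ has a simple factor of type III or IV. Then there are a prime $p$ and an element $d\in\End(\wh A)$, invertible modulo $p$, such that no $g\in U(A)$ has lower right entry congruent to $\pm d$ modulo $p$.
\end{lemma}

\begin{proof}
As in Section \ref{sec-albert}, we regard $\End(\wh A)$ as an order in $R_\QQ$, and $U(A)$ as a subgroup of $\mathrm{GL}_2(R_\QQ)$.

(i) \emph{An orthogonal representation.} We claim that, for some number field $L$, there is a nonzero $R_L$-module $W$ with the following two properties: it is a direct sum of pairwise non-isomorphic absolutely simple modules, and it has a nondegenerate alternating form $\omega$ such that $\omega(ry,y')=\omega(y,r^*y')$. It suffices to find such a module over $\overline\QQ$. A factor of type III gives a simple factor of $R_{\overline\QQ}$ on which $*$ is a symplectic involution, and we take $W$ to be its simple module. A factor of type IV gives two simple factors that are exchanged by $*$. In this case we take $W=W_1\oplus W_1^\vee$ with its standard alternating form, where $W_1$ is the simple module of one of the two factors and $R$ acts on $W_1^\vee$ through $*$.

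The bilinear form
\[
q\big((y_1,y_2),(y_1',y_2')\big)=\omega(y_1,y_2')-\omega(y_2,y_1')
\]
on $W\oplus W$ is symmetric and nondegenerate, and both summands are totally isotropic. By \eqref{eq-Omega}, the group $\bU(\QQ)$ acts on $W\oplus W$ by isometries of $q$.

(ii) \emph{The spinor norm.} Let $\theta:\mathrm O(q)\to L^\times/L^{\times2}$ be the spinor norm. The arithmetic group $U(A)$ is finitely generated \cite{BHC}. After adjoining finitely many square roots to $L$, we may therefore assume that $\theta$ is trivial on $U(A)$.

Let $g=\left(\begin{smallmatrix}\ast&b\\c&\delta\end{smallmatrix}\right)\in U(A)$, and suppose that $\delta$ is invertible in $R_\QQ$. The equations $g^*\Omega g=\Omega=g\Omega g^*$ show that $b\delta^{-1}$ and $\delta^{-1}c$ are self-adjoint. So we have a factorisation in $\bU(\QQ)$
\[
g=\begin{pmatrix}1&b\delta^{-1}\\0&1\end{pmatrix}\begin{pmatrix}(\delta^*)^{-1}&0\\0&\delta\end{pmatrix}\begin{pmatrix}1&0\\\delta^{-1}c&1\end{pmatrix}.
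\]
The outer factors are squares in $\bU(\QQ)$, so they have trivial spinor norm. The middle factor lies in the subgroup $\mathrm{GL}(W)\subset\mathrm O(q)$ that preserves both summands. On this subgroup, $\theta$ is the determinant modulo squares. Indeed, $\mathrm{SL}(W)$ is perfect, and the isometry $\mathrm{diag}(t^{-1},t)$ of a hyperbolic plane has spinor norm $t$. We conclude that
\begin{equation}\label{eq-square}
\det(\delta\,|\,W)\in L^{\times2}.
\end{equation}

(iii) \emph{The choice of $p$ and $d$.} In each simple summand $W_j$ of $W$, choose an $\OO_L$-lattice that is stable under $\End(\wh A)$. The map $R_L\to\prod_j\End_L(W_j)$ is surjective, so the corresponding map of orders is surjective modulo all but finitely many primes $\mathfrak p$ of $L$. Choose such a $\mathfrak p$ with residue field $\mathbb F_p$, where $p$ is an odd prime. We obtain a surjection of finite rings
\[
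\End(\wh A)/p\longrightarrow\prod_jM_{n_j}(\mathbb F_p),\qquad n_j=\dim W_j.
\]
Units lift along this surjection, by Lemma \ref{lem-bass}. Hence there is a $d\in\End(\wh A)$, invertible modulo $p$, such that $\det(d\,|\,W)$ is not a square modulo $\mathfrak p$. The same is true of $-d$, because $\dim W$ is even.

Suppose that some $g\in U(A)$ has $\delta\equiv\pm d$ modulo $p$. Then $\delta$ is invertible modulo $p$, so it is an isogeny. The algebraic integer $\det(\delta\,|\,W)$ is not a square modulo $\mathfrak p$, and this contradicts \eqref{eq-square}.
\end{proof}

\end{document}
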